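\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fs}{\mathfrak s}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\SU{{\rm SU}}
\def\SO{{\rm SO}}
\def\PGL{{\rm PGL}}
\def\Ad{{\rm Ad}}
\def\ad{{\rm ad}}
\def\Ind{{\rm Ind}}
\def\Lie{{\rm Lie}}
\def\sgn{{\rm sgn}}
\def\tr{{\rm tr}}

\begin{document}

\title[Image of the Adjoint Lifting]{Descent from $E_8$ and the image of the adjoint lifting for $\GL_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

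This paper proves the converse of the adjoint lifting from $\GL_3$ to $\GL_8$. Let $k$ be a number field with adele ring $\A$, and let $\Ad:\GL_3(\C)\to\GL_8(\C)$ be the action on $\mathfrak{sl}_3$. The (weak) adjoint lift of a cuspidal representation $\pi$ of $\GL_3$ is the isobaric representation $\Ad(\pi)$ of $\GL_8$ with Satake parameters $\Ad(c(\pi_v))$ for almost all $v$. Gan \cite[Thm. 7.2]{G} constructed it when $\pi$ has a discrete series local component, using the trace formula for ${\rm PGSO}_8$ twisted by triality. Gan, Shin and Takanashi \cite{GST} removed the local condition. Takanashi \cite[Thm. A]{T} then showed that the lifting respects the local Langlands correspondence at every place, and that $\Ad(\pi)$ determines $\pi$ up to twisting and duality.
\vskip 5pt

There remains the problem of the image. Call a representation $\Pi$ of $\GL_8(\A)$ {\it unitary isobaric} if it is an isobaric sum of unitary cuspidal representations. Fix any finite set $S$ of places containing the Archimedean places and those where $\Pi$ ramifies, and put
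\[ p_\wedge(\Pi)=-{\rm ord}_{s=1}L^S(s,\Pi,\wedge^3),\qquad p_\times(\Pi)=-{\rm ord}_{s=1}L^S(s,\Pi\times\Pi^\vee). \]
Our main result is:

\begin{thm}\label{T:image}
Let $\Pi$ be a unitary isobaric representation of $\GL_8$ over a number field. The following are equivalent:
\begin{itemize}
\item[(i)] $\Pi=\Ad(\pi)$ for a cuspidal representation $\pi$ of $\GL_3$;
\item[(ii)] $\Pi$ has trivial central character and $p_\wedge(\Pi)=p_\times(\Pi)$;
\item[(iii)] the trivial character is not a summand of $\Pi$, and $c(\Pi_v)$ meets $\Ad(\GL_3(\C))$ for almost all $v$.
\end{itemize}
In particular, a cuspidal $\Pi$ with trivial central character is an adjoint lift if and only if $L^S(s,\Pi,\wedge^3)$ has a pole at $s=1$.
\end{thm}

For a discrete orthogonal parameter, $p_\times(\Pi)$ is the order of the pole of the symmetric square L-function. The theorem thus gives a positive answer to the question at the end of \cite[\S 10]{G}, and it does so without assuming that $\Pi$ is orthogonal or even self-dual.
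\vskip 5pt

The closest earlier result is in \cite[\S\S 4--5]{T}. There $\Pi$ is the generic standard parameter of a discrete representation of ${\rm PGSO}_8$ with triality-invariant Satake parameters, and $\Pi$ does not contain the trivial character. Takanashi constructs $\pi$ case by case when $\Pi$ is not cuspidal, and leaves the cuspidal case as a conjecture. Such a $\Pi$ satisfies (iii) by \cite[Lemma 3.2]{T}, so Theorem \ref{T:image} covers the cuspidal case as well. The difficulty for the trace formula is that $\PGL_3(\C)$ and $G_2(\C)$ share a maximal torus in $\GL_8(\C)$, so that no single Satake parameter tells which of these two twisted endoscopic groups $\Pi$ comes from.
\vskip 5pt

As a second result, we remove the condition on the central character. For an \'etale quadratic $k$-algebra $K$, let $H_K$ be the associated quasi-split group $\SU_3$, which is $\SL_3$ if $K$ is split. Its L-group acts on $\mathfrak{sl}_3$, so it makes sense to say that $\Pi$ is a weak adjoint lift from $H_K$.

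\begin{thm}\label{T:general}
Let $\Pi$ be a unitary isobaric representation of $\GL_8$ with central character $\omega$. Then
\[ p_\wedge(\Pi)\le p_\times(\Pi). \]
If equality holds, then $\omega^6=1$ and $\Pi\otimes\omega^{-2}$ is the weak adjoint lift of a globally generic cuspidal representation of $H_K$, where $K$ corresponds to $\omega^3$.
\end{thm}

We mention two consequences. The first describes the poles at $s=1$ of the exterior cube L-function for $\GL_8$.

\begin{cor}\label{C:poles}
Let $\Pi$ be a unitary cuspidal representation of $\GL_8$. Then $L^S(s,\Pi,\wedge^3)$ has a pole at $s=1$ if and only if $\Pi=\Pi_0\otimes\chi$, where $\chi^3=1$ and $\Pi_0$ is the weak adjoint lift of a cuspidal representation of some $H_K$. The pole is then simple.
\end{cor}

The second is obtained by combining Theorem \ref{T:image} with \cite{GST} and \cite[Thm. A]{T}.

\begin{cor}
The adjoint lifting is a bijection from the cuspidal representations of $\GL_3$, taken up to twisting and duality, onto the unitary isobaric representations of $\GL_8$ with trivial central character and $p_\wedge=p_\times$.
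\end{cor}

The proofs of Theorems \ref{T:image} and \ref{T:general} use neither triality nor the existence of the adjoint lifting. We construct $\pi$ by an automorphic descent from $E_8$, a possibility raised in \cite[\S 10]{G}. After some background on $E_8$ in \S\ref{S:E8}, there are four steps.
\begin{itemize}
\item In \S\ref{S:orbits} we give a criterion for the nonvanishing of a Fourier coefficient of type $E_6(a_1)$. This coefficient is a function on some $H_K$.
\item In \S\ref{S:unitary} we show that the unitarity of a certain unramified representation of $E_8$ forces $c(\Pi_v)$ to fix a generic trivector.
\item In \S\ref{S:local} we compute the Satake parameters of the Fourier coefficient.
\item In \S\ref{S:residual} we use the equality $p_\wedge=p_\times$ to construct a square-integrable representation of $E_8$ to which these results apply.
\end{itemize}
The theorems are deduced in \S\ref{S:proofs}.
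\vskip 5pt

The descent method is due to Ginzburg, Rallis and Soudry \cite{GRS}; Hundley and Liu \cite{HL} used $E_7$ to descend from $\GL_7$ to $G_2$. We also borrow the deformation of Fourier coefficients from Gomez, Gourevitch and Sahi \cite{GGS}, the raising of orbits from Jiang, Liu and Savin \cite{JLS}, and the use of local unitarity to study poles from Kim \cite{Ki}. The Euler class argument in \S\ref{S:residual} is in the spirit of Kazhdan and Okounkov \cite{KO}.

\section{\bf Trivectors and $E_8$}\label{S:E8}

\subsection{\bf A grading}
Let $G$ be the split group of type $E_8$, with Lie algebra $\g$, Killing form $\kappa$ and Borel subgroup $TU$. Let $P=MU_P$ be the standard maximal parabolic subgroup of type $A_7$. The corresponding fundamental coweight $\varpi$ of $G^\vee$ defines a grading $\g^\vee=\bigoplus_{|j|\le3}\g^\vee_j$; we call $j$ the {\it level}. One has $M^\vee=\GL_8(\C)/\mu_3$ and
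\[ \g^\vee_0=\mathfrak{gl}_8,\qquad \g^\vee_1=\wedge^3\C^8,\qquad \g^\vee_2=\wedge^6\C^8,\qquad \g^\vee_3=\C^8\otimes\det. \]
Normalize the invariant form on $\g^\vee$ so that roots have square length $2$. Then $(\varpi,\varpi)=8$ and $\varpi\perp\mathfrak{sl}_8$. The roots of level $1$ are indexed by triples $I\subset\{1,\dots,8\}$, those of level $3$ are $\beta_1,\dots,\beta_8$, and
\begin{equation}\label{E:products}
(I,I')=|I\cap I'|-1,\qquad (I,\beta_i)=|I\cap\{i\}|.
\end{equation}

Let $F$ be a $p$-adic field with uniformizer $p_F$ and residue field of order $q$. Parabolic induction and the Jacquet functors $r$ are normalized. We identify an unramified character $\xi$ of $T(F)$ with an element of $T^\vee$ by the rule $\beta(\xi)=\xi(\beta(p_F))$, where a root $\beta$ of $G^\vee$ is viewed as a coroot of $G$. For semisimple $c\in\GL_8(\C)$, put
\[ \Theta(c)=\text{the irreducible spherical representation of $G(F)$ with parameter $cq^{\varpi}$.} \]
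We say that $c$ is {\it small} if its eigenvalues have absolute values $q^{a_i}$, where $|a_i|<1/2$ and the multiset $\{a_i\}$ is stable under negation. The Satake parameters of a unitary isobaric representation are small \cite{JS}.

\subsection{\bf Generic trivectors}
Let $\Gamma={\rm Aut}(\mathfrak{sl}_3)=\PGL_3(\C)\rtimes\Z/2\Z$, viewed in $\GL_8(\C)$. The group $\GL_8(\C)$ has an open orbit on $\wedge^3\C^8$. It contains the invariant trivector of $\mathfrak{sl}_3$, whose stabilizer has identity component $\PGL_3(\C)$ \cite{SK}. The normalizer of $\PGL_3(\C)$ is $\C^\times\times\Gamma$, so the full stabilizer is $\mu_3\times\Gamma$. The tangent map of the orbit gives
\begin{equation}\label{E:identity}
\Ad\otimes\Ad^\vee\simeq\Ad\oplus\wedge^3\Ad
\end{equation}
as representations of $\Gamma$; for $\PGL_3(\C)$ this is noted in \cite[\S 2]{G}.
\vskip 5pt

Up to conjugacy in $\GL_8(\C)$, the semisimple elements in the two components of $\Gamma$ are
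\begin{align*}
{\rm (I)}\qquad c&={\rm diag}(x,y,z,x^{-1},y^{-1},z^{-1},1,1),\qquad xyz=1;\\
{\rm (II)}\qquad c&={\rm diag}(u,-u,-u^{-2},u^{-1},-u^{-1},-u^2,1,-1).
\end{align*}
They have determinant $1$ and $-1$ respectively. The class (II) is that of $t\rtimes\sigma$, where $\sigma$ is the pinned involution and $u^2$ is the value of the highest root on $t$. (Recall that $\sigma$ acts by $-1$ on the highest root space.)

\subsection{\bf Some Levi subgroups}\label{SS:Levi}
Let $c$ be as in (I) or (II), and let $T_c$ be the torus of quotients of two matrices of that form. Let $L_c$ be the Levi subgroup of $G$ whose dual is the centralizer of $T_c$. Write $\sigma_c$ for the spherical representation of $L_c(F)$ with parameter $cq^\varpi$, so that $\Theta(c)$ is a subquotient of a representation induced from $\sigma_c$.

In case (I), $L_c$ has type $A_2+D_4$. The $A_2$ has simple roots $123$ and $456$. The $D_4$ has outer nodes $148$, $258$, $368$, and its central node is the level $0$ root $\epsilon_7-\epsilon_8$.
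\vskip 5pt

We shall use the following sets $\Delta$ of triples, which we call {\it allowed}.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Case & $\Delta$ & and its images under powers of & Type\\
\hline
(I) & $123,\ 456,\ 147,\ 258,\ 367$ & $(123)(456)$ & $A_2+A_3$\\
\hline
(II) & $123,\ 456,\ 158,\ 367,\ 248,\ 147$ & $(12)(45)$ & $A_2+A_3+A_1$\\
\hline
\end{tabular}
\end{center}
The types are read off from (\ref{E:products}): two triples are joined exactly when they are disjoint. These two root lattices have no proper even overlattice, so $\Delta$ is a base for the dual of a Levi subgroup $L_\Delta\subset L_c$. Every root in $\Delta$ takes the value $q$ on $cq^\varpi$. Hence $cq^\varpi$ is the Jacquet module of a character $\chi_\Delta$ of $L_\Delta(F)$, along the Borel subgroup $B_\Delta$ defined by $\Delta$. Thus, for every allowed $\Delta$, $\sigma_c$ is a subquotient of a representation induced from $\chi_\Delta$.

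\section{\bf Nilpotent Orbits and Fourier Coefficients}\label{S:orbits}

Facts about nilpotent orbits which are used without comment can be found in \cite[Chap. 5 and 13]{Ca} and \cite[Chap. 7 and 8]{CM}.

\subsection{\bf Three orbits}\label{SS:three}
Write $[n_1,n_2,\dots]$ for the sum of the irreducible representations of $\SL_2$ of dimensions $n_1,n_2,\dots$. We consider two $\mathfrak{sl}_2$-triples $(e,h,f)$ in $\g$, with $[h,f]=-2f$. Let $C$ be the identity component of the centralizer of the triple.
\begin{itemize}
\item The triple of type $A_7$ is regular in $M$. Here $C=\SL_2$, and its coroot is the coweight defining $P$. Decomposing the graded pieces gives
\begin{equation}\label{E:A7}
\g=[3,7,11,15]\boxtimes[1]\ \oplus\ [4,6,10,12,16]\boxtimes[2]\ \oplus\ [1,5,9,13]\boxtimes[3]\ \oplus\ [8]\boxtimes[4].
\end{equation}
\item The triple of type $E_6(a_1)$ is subregular in $E_6$. Over an algebraic closure, $C=\SL_3$ and
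\begin{equation}\label{E:E6}
\g=[3,5,7,9,11,11,15,17]\oplus\Lie(C)\oplus\mathfrak q,\qquad \mathfrak q=[5,9,13]\boxtimes({\rm std}\oplus{\rm std}^\vee).
\end{equation}
\end{itemize}
Let $(e',h',f')$ be a regular triple in $\Lie(C)$. In both cases, $\g$ has $28$ irreducible summands under the sum of the two triples. None is trivial and the largest is $[17]$. Hence $f+f'$ lies in $E_8(b_6)$, the only distinguished orbit of dimension $220$. The closure of this orbit is therefore contained in
\[ \mathcal Y=\{X\in\g:(\ad X)^{17}=0\}. \]

\begin{lemma}\label{L:slice}
Let $(e,h,f)$ be of type $E_6(a_1)$ and $0\ne y\in\mathfrak q\cap\g^e$. Then $f+y\notin\mathcal Y$.
\end{lemma}

\begin{proof}
Work over an algebraic closure, and suppose that $f+y\in\mathcal Y$. The closed set of such $y$ is stable under a maximal torus of $C$, and under the action of $\mathbb G_m$ with weights $2+\ad\,h$. The joint weights on $\mathfrak q\cap\g^e$ are the pairs $(\mu,n)$, where $\mu$ is a weight of ${\rm std}\oplus{\rm std}^\vee$ and $n\in\{6,10,14\}$. They lie in an open half-space and no two are proportional. Passing to a limit, we may replace $y$ by its component on an extremal ray, and so assume that $y$ is a weight vector.

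Then $y$ lies in a subalgebra $\mathfrak e_7\supset\mathfrak e_6$. The nilpotent element $f+y\neq f$ lies in the Slodowy slice of $f$ in $\mathfrak e_7$, so its orbit there has dimension greater than $118$. This orbit is one of $E_6$, $E_7(a_3)$, $E_7(a_2)$, $E_7(a_1)$, $E_7$. On each of these $(\ad X)^{18}\ne0$, a contradiction.
\end{proof}

\subsection{\bf Root exchange}\label{SS:exchange}
Fix a nontrivial character $\psi$ of $k\backslash\A$ or of $F$. For a unipotent group $V=\exp\fv$ and $X\in\g$ with $\kappa(X,[\fv,\fv])=0$, put $\psi_X(\exp Y)=\psi(\kappa(X,Y))$.

Let $(e,h,f)$ be one of our triples. Let $Z\in\Lie(C)$ be semisimple with rational eigenvalues, such that no nonzero vector has $h$-weight $1$ and $Z$-weight $0$. Following \cite{GGS}, for $t\ge0$ let $\fv_t$ be the sum of the eigenspaces of $h+tZ$ with eigenvalue $>1$. The $1$-eigenspace splits as $\fw_t^+\oplus\fw_t^-$ according to the sign of the $Z$-weight, and it vanishes for all but finitely many $t$. Put
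\[ \fv_{t\pm}=\fv_t\oplus\fw_t^\pm,\qquad \mathfrak r_t=\fw_t^+\cap\g^f, \]
so that $\fv_{t\pm}=\fv_{t\pm\epsilon}$ for small $\epsilon>0$. We write $V_t$, $V_{t\pm}$, $R_t$ for the images under $\exp$. By $\mathfrak{sl}_2$-theory,
\begin{equation}\label{E:pairing}
\kappa(f,[\cdot,\cdot])\text{ vanishes on each $\fw_t^\pm$ and pairs $\fw_t^-$ perfectly with $\fw_t^+/\mathfrak r_t$.}
\end{equation}

Let $\Theta$ be a $G(\A)$-stable space of smooth functions on $G(k)\backslash G(\A)$. We say that $\Theta$ {\it supports} $(V,\psi_X)$ if
\[ \varphi_{V,\psi_X}(g)=\int_{V(k)\backslash V(\A)}\varphi(vg)\,\overline{\psi_X(v)}\,dv \]
is nonzero for some $\varphi\in\Theta$.

\begin{lemma}\label{L:exchange}
Suppose that both triples are defined over $k$, and take $Z=h'/2$. Let $U'$ be the maximal unipotent subgroup of $C$ on which $Z$ is positive.

\noindent(i) If $\Theta$ supports $(V_t,\psi_f)$ for large $t$, then it supports $(V_{0+},\psi_f)$.

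\noindent(ii) $\Theta$ supports $(V_{0+}U',\psi_{f+f'})$ if and only if it supports $(V_2,\psi_{f+f'})$.
\end{lemma}

\begin{proof}
By (\ref{E:pairing}) and the root exchange lemma \cite[Lemma 7.1 and Cor. 7.1]{GRS}, $\Theta$ supports $(V_{t+},\psi_f)$ if and only if it supports $(V_{t-}R_t,\psi_f)$. In that case it supports $(V_{t-},\psi_f)$, and (i) follows.

Now let $0<t<2$. By (\ref{E:A7}) and (\ref{E:E6}), a vector in $\g^f$ of $h$-weight $-m<0$ has $h'$-weights at most $m$. Hence $\mathfrak r_t\subset\mathfrak u'$. The element $f'$ pairs only with vectors of $h$-weight $0$ and $Z$-weight $1$, and these do not occur in brackets of elements of $\fv_t+\fw_t^++\fw_t^-+\mathfrak u'$. Also $\mathfrak u'$ centralizes $f$. Hence the root exchange lemma applies over the group $V_tU'$ with the character $\psi_{f+f'}$, and lets us pass between $V_{t-}U'$ and $V_{t+}U'$. Finally, $h+h'$ has even eigenvalues, so $V_{2-}U'=V_2$.
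\end{proof}

\subsection{\bf The descent}
Let $\psi_M$ be a character of $U(k)\backslash U(\A)$ which is generic on $U\cap M$ and trivial on $U_P$.

\begin{prop}\label{P:nonzero}
Suppose that $\Theta$ supports $(U,\psi_M)$. Then there is a triple $(e,h,f)$ of type $E_6(a_1)$ over $k$, with $C\simeq H_K$ for some $K$, and there is $\varphi\in\Theta$, such that the function
\[ \mathcal D(\varphi)=\varphi_{V_0,\psi_f}\big|_{H_K(\A)} \]
on $H_K(k)\backslash H_K(\A)$ has a nonzero Whittaker coefficient.
\end{prop}

\begin{proof}
Start with the triple of type $A_7$ for which $(V_t,\psi_f)=(U,\psi_M)$ for large $t$. By Lemma \ref{L:exchange}(i), $\Theta$ supports $(V_{0+},\psi_f)$. We claim that the functions $\varphi_{V_{0+},\psi_f}$ are not all left invariant under $U'(\A)$.

By (\ref{E:A7}), the symplectic space $\fw_0^+\oplus\fw_0^-$ is $5\cdot[2]\oplus[4]$ as a representation of $C=\SL_2$. Its Dynkin index $5+10$ is odd, so the metaplectic cover pulls back to the nontrivial double cover ${\rm Mp}_2(\A)$. Let $V=\exp(\fv_0\oplus\fw_0^+\oplus\fw_0^-)$. Let $\Omega$ be the Weil representation of $V(\A)\rtimes{\rm Mp}_2(\A)$ on Schwartz functions $\Phi$ on $\fw_0^-(\A)$, with theta series $\theta_\Phi$. Then
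\[ g\mapsto\int_{V(k)\backslash V(\A)}\varphi(vg)\,\overline{\theta_\Phi(vg)}\,dv=\int_{V_{0+}(\A)\backslash V(\A)}\varphi_{V_{0+},\psi_f}(vg)\,\overline{(\Omega(vg)\Phi)(0)}\,dv \]
is a genuine function on $\SL_2(k)\backslash{\rm Mp}_2(\A)$. Suppose that the claim fails. Since $U'$ preserves $\fw_0^+$, the right side is left invariant under $U'(\A)$. Now $U'(\A)$ and $\SL_2(k)$ generate a group containing the kernel of the cover, so the function vanishes. As $\Phi$ is arbitrary, $\varphi_{V_{0+},\psi_f}=0$ for all $\varphi$, which is absurd.

Thus $\Theta$ supports $(V_{0+}U',\psi_{f+f'})$ for some rational $f'\neq0$. By Lemma \ref{L:exchange}(ii) it supports $(V_2,\psi_{f+f'})$. This pair depends only on the sum of the two triples, which has type $E_8(b_6)$.

The centralizer of a triple of type $E_8(b_6)$ is a form of $S_3$. Its unique subgroup of order $3$ is defined over $k$. By \S\ref{SS:three}, the centralizer of this subgroup has type $E_6\times A_2$, and the two components of the triple are of type $E_6(a_1)$ and regular. Both factors, and hence both components, are defined over $k$. The $A_2$ factor is simply connected and has a rational regular nilpotent element, so it is some $H_K$. Applying Lemma \ref{L:exchange}(ii) to this new pair of triples proves the proposition, since $V_{0+}=V_0$ for $E_6(a_1)$.
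\end{proof}

\section{\bf Unitary Unramified Representations}\label{S:unitary}

The aim of this section is the following local result.

\begin{prop}\label{P:unitary}
If $c$ is small and $\Theta(c)$ is unitary, then $c$ is conjugate to an element of $\mu_3\times\Gamma$.
\end{prop}

\subsection{\bf The spherical unitary dual}
For a complex simple Lie algebra $\z$, let ${\rm CS}(\z)$ be its $0$-complementary series. This is the set of real elements $\nu$ of a Cartan subalgebra for which the spherical principal series of the graded Hecke algebra of $\z$ is irreducible and unitary. It is normalized so that reducibility occurs when a root takes the value $1$. These sets are listed in \cite{Ba,BC,BCP}. We need only the following consequences of the lists.
\begin{itemize}
\item[(a)] In types $A$ and $C$, $|\alpha(\nu)|<1$ for every root $\alpha$.
\item[(b)] In types $B_n$ and $D_n$, the standard coordinates satisfy $|\nu_j|<1$. In type $D_n$ one also has $\sum|\nu_j|<n/2$. Indeed, the interlacing condition matches the coordinates with $|\nu_j|\ge1/2$ injectively with coordinates such that $|\nu_l|<1-|\nu_j|$.
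\item[(c)] In the exceptional types, $|\alpha(\nu)|<2$ for every root $\alpha$. Indeed, for dominant $\nu$, every root of height at most half the Coxeter number is $<1$, and the highest root is a sum of two such roots.
\end{itemize}

Write a Satake parameter of $G(F)$ as $s_eq^{\lambda}$, with $s_e$ compact and $\lambda$ real. Let $\g'$ be the centralizer of $s_e$ in $\g^\vee$. Take a generic element $X$ of the $1$-eigenspace of $\lambda$ on $\g'$, and complete it to a triple $(X,\eta,X^-)$ in $\g'$ with $\lambda$-weights $1,0,-1$. Then $\nu=\lambda-\eta/2$ lies in the centralizer $\z$ of the triple in $\g'$. The reduction to real parameters of Barbasch and Moy \cite{BM1,BM2} and the classification of Barbasch and Ciubotaru (\cite[Thm. 1.3]{BC}; see also \cite{Ba,BCP}) give:

\begin{thm}\label{T:BC}
Suppose that the spherical representation with parameter $s_eq^\lambda$ is unitary, and that $(\g',X)$ is not of type $(E_8,4A_1)$. Then $\nu\in[\z,\z]$, and the component of $\nu$ in each simple factor $\z_i$ lies in ${\rm CS}(\z_i)$.
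\end{thm}

\subsection{\bf An inequality}

\begin{lemma}\label{L:voronoi}
Let $\z$ be simple and $\nu\in{\rm CS}(\z)$. Let $x\ne0$ be an element of the Cartan subalgebra on which all roots are integral. If $\z$ has type $E_6$ or $E_7$, assume that $(x,x)\ge16/3$ or $(x,x)\ge6$ respectively. Then $(\nu,x)<(x,x)$.
\end{lemma}

\begin{proof}
In types $A$ and $C$, use the Killing form: $\sum\alpha(\nu)\alpha(x)<\sum|\alpha(x)|\le\sum\alpha(x)^2$. In types $B$ and $D$, the same argument in coordinates works if the $x_j$ are integers. Otherwise $\z$ has type $D_n$, all $x_j\in\frac12+\Z$, and
\[ \sum\nu_jx_j\le\tfrac12\sum|\nu_j|+\sum\bigl(|x_j|-\tfrac12\bigr)<\sum\bigl(|x_j|-\tfrac14\bigr)\le\sum x_j^2. \]
In the exceptional types, (c) says that $\nu/2$ is interior to the Voronoi cell of the coroot lattice. For $G_2$, $F_4$ and $E_8$ this lattice contains $x$, so $|\nu/2|<|\nu/2-x|$, as required. For $E_6$ and $E_7$, the cell has square radius $4/3$ and $3/2$ respectively, so $|\nu|<|x|$.
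\end{proof}

\subsection{\bf Proof of Proposition \ref{P:unitary}}
Write $c=c_eq^a$ with $a={\rm diag}(a_i)$, so that $\lambda=\varpi+a$. On the levels $0,\pm1,\pm2,\pm3$, the eigenvalues of $\ad\,a$ are smaller in absolute value than $1,\frac32,1,\frac12$ respectively. Hence the $1$-eigenspace of $\lambda$ on $\g'$ is the space of $c$-fixed vectors in $\g_1^\vee$. We may take the triple $(X,\eta,X^-)$ to be fixed by $c$ and of levels $1,0,-1$. Then $a$ and
\[ x=\varpi-\eta/2 \]
are commuting elements of $\z$, and $\nu=x+a$. It suffices to show that $x=0$. For then $[\g_0^\vee,X]=\g_1^\vee$, so that $c$ fixes a trivector in the open orbit.

We have $(a,\varpi)=0$, since $\sum a_i=0$, and $(a,\eta)=([a,X],X^-)=0$. Therefore
\begin{equation}\label{E:orth}
(\nu,x)=(x,x).
\end{equation}
On the other hand, $x$ acts on $\z$ as $\varpi$ does, so with integer eigenvalues. If $x\ne0$, then Theorem \ref{T:BC} and Lemma \ref{L:voronoi}, summed over the simple factors of $\z$, contradict (\ref{E:orth}). It remains to check the provisos in these two results.
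\vskip 5pt

Suppose that $\g'=\g^\vee$ and $X\ne0$. Then $c_e\in\mu_3$ and some triple $I$ has $\sum_{i\in I}a_i=0$. Choose an involution $i\mapsto i'$ without fixed points such that $a_{i'}=-a_i$. If no $a_i$ is zero, then $I$ and $I'$ are disjoint. If $a_i=0$, take instead $\{i,j,j'\}$ and $\{i',l,l'\}$. In either case two disjoint triples are fixed by $c$, and the sum of their root vectors has type $A_2$. As $X$ is generic, $(\ad X)^4\ne0$. So $X$ is not of type $4A_1$.

Suppose next that $\z_i$ has type $E_6$ or $E_7$. Its centralizer $\mathfrak y$ in $\g^\vee$ has type $A_2$ or $A_1$ and contains the triple, and $\varpi$ and $a$ lie in $\z_i\oplus\mathfrak y$. The component of $\lambda$ in $\mathfrak y$ is $\eta/2+\nu'$ with $\nu'\in\z\cap\mathfrak y$. If $X\ne0$, then $\z\cap\mathfrak y$ is abelian and $\nu'=0$. If $X=0$, then $\nu'$ is bounded by (a). In both cases the eigenvalues of $\lambda$ on $\mathfrak y$ are at most $2$. Since they exceed $5/2$ on level $3$, only the levels $|j|\le2$ occur in $\mathfrak y$. Hence the component of $\varpi$ in $\mathfrak y$ has square length at most $8/3$ or $2$ respectively. Its component in $\z_i$ is that of $x$, and has square length at least $16/3$ or $6$ respectively. \qed

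\section{\bf Unramified Descent}\label{S:local}

In this section, $(e,h,f)$ is a triple of type $E_6(a_1)$ over $F$, and $C=H$ is either $\SL_3$ or the unramified $\SU_3$. For a smooth representation $\Theta$ of $G(F)$, the twisted Jacquet module $J(\Theta)=\Theta_{V_0,\psi_f}$ is a representation of $H(F)$. We shall prove:

\begin{prop}\label{P:local}
Let $c\in\Gamma$ be small, and let $\pi$ be an irreducible spherical subquotient of $J(\Theta(c))$. Then $\Ad(c(\pi))$ is conjugate to $c$ in $\GL_8(\C)$. In particular, $H$ is split if and only if $\det c=1$.
\end{prop}

\subsection{\bf A vanishing criterion}
Let $L$ be a split reductive group and $\mathcal X$ a closed invariant subvariety of its Lie algebra. We say that a smooth representation $\tau$ of $L(F)$ is {\it carried by} $\mathcal X$ if, for every unipotent subgroup $V$ and character $\psi_X$ with $\tau_{V,\psi_X}\ne0$, the affine space $X+\fv^\perp$ meets $\mathcal X(F)$. This property passes to subquotients. A character is carried by $0$.

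\begin{lemma}\label{L:mackey}
Let $P'=L'N'$ be a parabolic subgroup of $L$, and let $\tau$ be a representation of $L'(F)$ carried by $\mathcal X$. If $(\Ind_{P'}^L\tau)_{V,\psi_X}\ne0$, then $X+\fv^\perp$ meets an $L(F)$-conjugate of $\mathcal X(F)+\mathfrak n'(F)$.
\end{lemma}

\begin{proof}
Apply the localization principle \cite[\S 6]{BZ1} to the action of $V$ on $P'\backslash L$. After conjugating $(V,X)$, we get $\tau_{V\cap P',\psi_X}\ne0$. So $\psi_X$ descends to the image of $V\cap P'$ in $L'$, and agrees there with $\psi_{X'}$ for some $X'\in\mathcal X(F)$. Then $X-X'\in(\fv\cap\mathfrak p')^\perp=\fv^\perp+\mathfrak n'$.
\end{proof}

\begin{lemma}\label{L:carried}
For semisimple $c\in\Gamma$, the representation $\Theta(c)$ is carried by $\mathcal Y$.
\end{lemma}

\begin{proof}
The zeros of the weighted diagram of $E_8(b_6)$ form $A_2+A_3+A_1$. So $E_8(b_6)$ is the Richardson orbit of this Levi subgroup, and case (II) follows from \S\ref{SS:Levi} and Lemma \ref{L:mackey}.

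The minimal orbit $\mathcal O$ of $D_4$ and the zero orbit of $A_3+A_1$ both induce the orbit $(3^2,1^4)$ of $D_5$. Hence $0\times\mathcal O$ in $A_2+D_4$ also induces $E_8(b_6)$. In case (I), the factor $A_2$ acts trivially on $\sigma_c$. Isogenies are harmless, so it suffices to show that the spherical representation $\tau$ of $\SO_8$ with parameter $(q^2,q,q,1)$ is carried by $\overline{\mathcal O}$.

Realize the Weil representation of $\SO_8\times\SL_2$ on $C_c^\infty(F^4\otimes F^2)$. The Siegel Levi subgroup $\GL_4$ and $\SL_2$ act geometrically, and the unipotent radical $N$ acts by multiplication. Evaluation at $0$ maps the $\SL_2$-coinvariants to $\Ind\,|\det|^{-1/2}$, and the image contains the spherical vector. So $\tau$ is a subquotient of these coinvariants.

Suppose that $\tau_{V,\psi_X}\ne0$. We may assume that $V\subset\GL_4N$, so that $\mathfrak n\subset\fv^\perp$. By localization, there is a point $(x_1,x_2)$ whose stabilizer in $V\times\SL_2$ acts on the fiber by $\psi_X$. There are three cases.
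\begin{itemize}
\item If the point is $0$, then $X\in\fv^\perp$.
\item If it has rank $1$, then $X$ vanishes on the stabilizer in $\fv$ of a line in $F^4$. So $X$ is congruent modulo $\fv^\perp$ to a nilpotent element of $\mathfrak{gl}_4$ of rank at most $1$.
\item If it has rank $2$, view $\xi=x_1\wedge x_2\in\mathcal O$ in the opposite nilradical. Then $X-\xi$ vanishes on $\fv\cap(\mathfrak{gl}_4^\xi+\mathfrak n)$. Hence $X\equiv\xi+[Y,\xi]\equiv\Ad(\exp Y)\xi$ modulo $\fv^\perp$, for some $Y\in\mathfrak n$.
\end{itemize}
In each case $X+\fv^\perp$ meets $\overline{\mathcal O}(F)$.
\end{proof}

\subsection{\bf Jacquet module of the descent}
Let $B_H=T_HU_H$ be a Borel subgroup of $H$ and $A$ the maximal split torus of $T_H$. In the usual coordinates on $\SL_3$, put $\theta^\vee=(1,0,-1)$ and $\alpha^\vee=(0,1,-1)$. Take
\[ Z=(\tfrac43,\tfrac13,-\tfrac53)\ \text{ if $H$ is split},\qquad Z=(1,0,-1)\ \text{ otherwise}. \]
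Let $Q=LU_Q$ be the parabolic subgroup of $G$ defined by $Z$. Then $L$ is the centralizer of $A$, and has type $E_6$ or $E_7$ respectively. Write $J_L$ for the twisted Jacquet functor along $(V_0\cap L,\psi_f)$. Let $\delta_{\mathfrak q}$ be the modulus character of $A$ on $\mathfrak q\cap\g^f\cap\mathfrak u_Q$. By (\ref{E:E6}), $\delta_{\mathfrak q}^{1/2}$ takes the value $q^{-3}$ on $\theta^\vee(p_F)$, and also on $\alpha^\vee(p_F)$ when $H$ is split.
\vskip 5pt

We shall use the following observation twice; weights refer to a fixed $h+tZ$.
\begin{itemize}
\item[($*$)] Let $y\in\g^e$ have weights $>-2$, and let $z\in\g$ have weights $>d$, where $d\ge-2$. Then $f+y+z$ is conjugate over $F$ to $f+y+z'$, where $z'\in\g^e$ has weights $>d$.
\end{itemize}
Indeed, $\g=\g^e\oplus[f,\g]$, and conjugation by $\exp Y$ removes a component $[f,Y]$ of $z$ at the cost of terms of higher weight.

\begin{lemma}\label{L:jacquet}
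If $\Theta$ is carried by $\mathcal Y$, then
\[ r_{B_H}(J(\Theta))\simeq J_L(r_Q(\Theta))\otimes\delta_{\mathfrak q}^{1/2}\qquad\text{as representations of $A(F)$.} \]
\end{lemma}

\begin{proof}
We claim that $R_t$ acts trivially on $\Theta_{V_tU_H,\psi_f}$ for all $t>0$. For $t\le1$ this is clear, since $\mathfrak r_t\subset\mathfrak u_H$ by (\ref{E:E6}). Let $t>1$, so that $U_H\subset V_t$, and suppose that the claim fails. Then $R_t$ has nonzero coinvariants for a nontrivial character. By (\ref{E:pairing}) and the Stone--von Neumann theorem, $\Theta_{V_{t+},\psi_{f+y}}\ne0$ for some nonzero $y\in\g^e$ of $(h+tZ)$-weight $-1$ and negative $Z$-weights.

Take weights with respect to $h+(t+\epsilon)Z$. Those of $y$ lie in $(-2,-1)$, and $\fv_{t+}^\perp$ is the sum of the weight spaces of weight $>-1$. By the hypothesis and ($*$), $\mathcal Y$ contains $f+y+z$ for some $z\in\g^e$ with weights $>-1$. Since $t>1$, neither $y$ nor $z$ has a component in $\Lie(H)$ of negative $Z$-weight. So all components of $y+z$ of negative $Z$-weight lie in $\mathfrak q$.

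Let $t'>t$ be minimal such that $y+z$ has a nonzero component $y'$ of $(h+t'Z)$-weight $-2$. Then $y'\in\mathfrak q\cap\g^e$. Contracting with the weights $2+\ad(h+t'Z)$ gives $f+y'\in\mathcal Y$. This contradicts Lemma \ref{L:slice} and proves the claim.

Thus $\Theta_{V_tU_H,\psi_f}$ is a module for the Heisenberg group of $\fw_t^-\oplus\fw_t^+/\mathfrak r_t$, and so is a multiple of $C_c^\infty(\fw_t^-)$. The coinvariants for $\fw_t^+$ are given by evaluation at $0$, and those for $\fw_t^-$ by integration. Hence, as representations of $A(F)$,
\[ \Theta_{V_{t-}U_H,\psi_f}\simeq\Theta_{V_{t+}U_H,\psi_f}\otimes|{\det}_{\fw_t^-}|. \]
For large $t$ one has $V_t=(V_0\cap L)U_Q$. The sum of all the $\fw_t^-$ is $\fv_0\cap\overline{\mathfrak u}_Q$. Each $A$-weight space $\mathfrak b$ of $\g$ has even $h$-weights, so $\dim\mathfrak b=2\dim(\mathfrak b\cap\fv_0)+\dim\mathfrak b^f$. The product of all the twists is therefore $(\delta_Q^{-1}\delta_{B_H}\delta_{\mathfrak q})^{1/2}$, which gives the lemma.
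\end{proof}

\begin{lemma}\label{L:size}
Let $P'=L'N'$ be a parabolic subgroup of $L$, and suppose that $J_L$ is nonzero on a representation induced from a character of $L'(F)$.

\noindent(i) If $H$ is split, then $L'$ has at most one positive root.

\noindent(ii) If $H$ is not split, then $L'$ has at most four positive roots and is not of type $A_2+A_1$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:mackey} and ($*$) for $L$, an $L(F)$-conjugate of $\mathfrak n'$ meets the Slodowy slice of $f$. The orbit of $f$ has dimension $70$ in $E_6$ and $118$ in $E_7$. Hence $\dim\mathfrak n'\ge35$ or $59$ respectively, which gives the bounds.

Suppose that $L$ has type $E_7$ and $L'$ has type $A_2+A_1$, and work in the derived group of $L$. Since $\dim\mathfrak n'=59$, the point of the slice is $f$ itself. So we may assume that $f$ is a Richardson element of $\mathfrak n'$.

Choose a minuscule coweight $\mu$ of $E_7$ which is orthogonal to neither simple factor of $L'$. Its projection to the span of the coroots of $L'$ has square length $\frac23+\frac12<\frac32=(\mu,\mu)$. Hence some character of $P'$ is nontrivial on $\mu$. The $E_6$ centralizing $\mu$ meets $P'$ in a parabolic subgroup of type $A_1$. So $\mathfrak n'$ contains an element of type $E_6(a_1)$ fixed by $\mu$. This is again a Richardson element, and hence is $P'(\overline F)$-conjugate to $f$.

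It follows that an $F$-rational character of $P'$ is nontrivial on the connected stabilizer of $f$ in $P'$. So the centralizer of $f$ in $E_7$ contains a nontrivial split torus. But a maximal torus of this centralizer is the one-dimensional torus $(T_H\cap E_7)^0$, which is anisotropic when $H$ is not split.
\end{proof}

\subsection{\bf Proof of Proposition \ref{P:local}}
Take $c={\rm diag}(c_1,\dots,c_8)$ in the form (I) or (II), and put $s=cq^\varpi$. By the Langlands classification, $\pi$ embeds in $\Ind_{B_H}^H\chi$ for an unramified $\chi$ with $|\chi(\gamma(p_F))|\ge1$ for all positive rational coroots $\gamma$. By Lemmas \ref{L:carried} and \ref{L:jacquet}, the character $\xi=\chi\delta_{\mathfrak q}^{-1/2}$ of $A(F)$ is a subquotient of $J_L(r_Q(\Theta(c)))$.

We apply the geometric lemma \cite{BZ2} twice. First, after conjugating the triple together with $(H,A,Q,\xi)$, we may assume that $A\subset T$ and that $\xi$ occurs in
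\[ J_L\bigl(\Ind_{L\cap L_c}^L\,r_{Q\cap L_c}(\sigma_c)\bigr). \]
Now let $\Delta$ be any allowed set. After a further conjugation by the Weyl group of $L_c$, we may assume that $Q\supset B_\Delta$ and that $\xi$ occurs in
\begin{equation}\label{E:piece}
J_L\bigl(\Ind_{L\cap L_\Delta}^L\,r_{Q\cap L_\Delta}(\chi_\Delta)\bigr).
\end{equation}
In particular $\xi=s|_{A(F)}$.

The cocharacter $\theta^\vee$ is a coroot of $G$, that is, a root $\beta$ of $G^\vee$. It satisfies
\[ |\beta(s)|=q^3\,|\chi(\theta^\vee(p_F))|\ge q^3. \]
Since $c$ is small, $\beta$ has level $3$, say $\beta=\beta_i$. If $H$ is split, then likewise $\alpha^\vee=\beta_j$ for some $j\ne i$. Thus
\begin{equation}\label{E:values}
\chi(\theta^\vee(p_F))=c_i\det c,\qquad\chi(\alpha^\vee(p_F))=c_j\det c.
\end{equation}
The second conjugation changes neither these values nor the restrictions of $\beta_i$ and $\beta_j$ to $T_c$. Inspecting (I) and (II), we see that {\it $i$ and $j$ do not depend on $\Delta$}, except that $7$ and $8$ may be interchanged in case (I).

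By (\ref{E:products}), the triples in $\Delta$ which avoid $i$ (and $j$, if $H$ is split) are simple roots for $L\cap L_\Delta$. We call them the {\it remaining} triples. As (\ref{E:piece}) is nonzero, Lemma \ref{L:size} applies to them, for every allowed $\Delta$. We examine the four cases in turn.
\vskip 5pt

\noindent{\it Case (I), $H$ split.} At most one triple may remain. If $\{i,j\}=\{7,8\}$, then $123$ and $456$ remain. If exactly one index is at most $6$, choose $\Delta$ so that it shares a triple with $7$. Then two triples remain, whether the other index is $7$ or $8$. So $i,j\le6$. Each lies in two of the five triples, so they lie in no common triple. Up to permuting $x,y,z$ and inverting all three, we get $(c_i,c_j)=(x,y^{-1})$. By (\ref{E:values}), the positive roots take the values $x$, $y^{-1}$ and $xy=z^{-1}$ on $c(\pi)$. Hence $\Ad(c(\pi))$ is conjugate to $c$.
\vskip 5pt

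\noindent{\it Case (I), $H$ not split.} For $i=8$ the remaining triples form $A_2+2A_1$, and for $i=7$ they form $A_2+A_1$. For $i\le6$, choose $\Delta$ as above; they then form $A_2+A_1$. So this case does not occur.
\vskip 5pt

\noindent{\it Case (II), $H$ split.} The indices $i,j$ must meet five of the six triples. For the $\Delta$ containing $147$, only $1$ and $4$ lie in three triples, so $\{i,j\}$ meets $\{1,4\}$. The other $\Delta$ shows that it meets $\{2,5\}$. But then $i$ and $j$ lie together in one of $123$, $158$, $248$, $456$, and meet only four triples. So this case does not occur.
\vskip 5pt

\noindent{\it Case (II), $H$ not split.} For the $\Delta$ containing $147$ and for $i\in\{2,5,7,8\}$, the remaining triples form $A_2+2A_1$. The other $\Delta$ excludes $i\in\{1,4\}$. So $i$ is $3$ or $6$, and $\chi(\theta^\vee(p_F))=u^{\pm2}$ by (\ref{E:values}). If $c(\pi)=t\rtimes\sigma$, this number is the value of the highest root on $t$. Hence $\Ad(c(\pi))$ is conjugate to $c$. \qed

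\section{\bf A Residual Representation of $E_8$}\label{S:residual}

Let $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ be unitary isobaric, with isomorphic summands adjacent, and write $c_v=c(\Pi_v)$. In this section we prove:

\begin{prop}\label{P:residual}
One has $p_\wedge(\Pi)\le p_\times(\Pi)$. If equality holds, there is an irreducible representation $\Theta$ in the discrete spectrum of $G$ which supports $(U,\psi_M)$, such that $\Theta_v\simeq\Theta(c_v^{-1})$ for all $v\notin S$.
\end{prop}

\subsection{\bf L-functions}
The map $\GL_8(\C)\to M^\vee$ is dual to an isogeny $M\to\GL_8$. Pulling back $\Pi_1\otimes\dots\otimes\Pi_r$ gives a generic cuspidal representation $\sigma$ of a standard Levi subgroup $M_0\subset M$. It is irreducible, because the center of $M_0$ is a split torus and so $M_0(\A)$ maps onto the adelic points of the adjoint group.

Let $\mathfrak a$ be the Lie algebra of the center of $M_0^\vee$; it has dimension $r$ and contains $\varpi$. For $\lambda\in\mathfrak a$, the twist $\sigma_\lambda$ has Satake parameters $c_vq_v^{-\lambda}$. The nonzero weights $\beta$ of $\mathfrak a$ on $\g^\vee$ are the {\it relative roots}. Put $L(s,\beta)=L^S(s,\sigma,\g^\vee_\beta)$. These are Langlands--Shahidi L-functions, and so are meromorphic \cite{Sh}. Their product over the $\beta$ of level $1$ is $L^S(s,\Pi,\wedge^3)$. Those of level $0$ are the $L^S(s,\Pi_i\times\Pi_j^\vee)$ with $i\neq j$.

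\begin{lemma}\label{L:two}
If $\beta$ has positive level, then $L(s,\beta)$ is finite and nonzero for real $s\ge2$.
\end{lemma}

\begin{proof}
By \cite{LRS}, the eigenvalues of $c_v^{\pm1}$ are at most $q_v^{1/2-1/65}$ in absolute value. This settles levels $2$ and $3$. For level $1$, it shows that the terms of $\log L(s,\beta)$ involving $q_v^{-ms}$ with $m\ge2$ have bounded sum for $s\ge2$.

Put $t_{i,m}=\tr\,c(\Pi_{i,v})^m$. The simple pole of $L^S(s,\Pi_i\times\Pi_i^\vee)$ gives
\[ \sum_v|t_{i,m}|^2q_v^{-m-\epsilon}\le m\log(1/\epsilon)+O(1)\qquad(\epsilon\to0^+). \]
The trace of $c_v$ on $\g^\vee_\beta$ is a linear combination of terms $t_{i,1}t_{j,1}t_{l,1}$ and $t_{i,2}t_{j,1}$, together with at most one term $t_{i,3}/3$. By Cauchy--Schwarz, the terms of the first two kinds are absolutely summable against $q_v^{-s}$ for $s>3/2$, while
\[ \frac13\sum_v|t_{i,3}|\,q_v^{-2-\epsilon}\le\frac1{\sqrt3}\log(1/\epsilon)+O(1). \]
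So the Euler product converges for $s>2$. Its order at $s=2$ is an integer of absolute value at most $1/\sqrt3$, and hence is zero.
\end{proof}

\subsection{\bf A root system}
Each indivisible relative root $\beta$ gives a global intertwining operator of rank one for $\sigma_\lambda$, which depends on $z=\beta(\lambda)$. On vectors spherical outside $S$, it is the product of the local operators in $S$ with
\[ \prod_{j\ge1}\frac{L(jz,j\beta)}{L(1+jz,j\beta)}. \]
By Langlands' theory \cite[IV.1.11, IV.3.12]{MW}, it is holomorphic at $z=0$ and has at most a simple pole at $z=1$. If it has such a pole, then the reflection $s_\beta$ of $\mathfrak a$ is induced by an element of $G(k)$ which normalizes $M_0$ and fixes the class of $\sigma$.

Let $\Sigma$ be the set of indivisible $\beta$ for which there is a pole at $z=1$, and let $\Sigma_j$ be its part of level $j$. For $\beta\in\Sigma$, the reflection $s_\beta$ preserves $\Sigma$. It also preserves the lattice spanned by the relative roots, in which $\beta$ is primitive. Hence $\Sigma$ is a reduced crystallographic root system. Let $\fs=\bigoplus\fs_j$ be the complex reductive Lie algebra with Cartan subalgebra $\mathfrak a$ and roots $\Sigma$, graded by $\varpi$.

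The local exponents of the $\Pi_i$ lie in $(-\frac12,\frac12)$. So the local operators converge at $z=1$ if $\beta$ has level $0$, and at $\lambda=\varpi$ if $\beta$ has level $2$ or $3$. Moreover, a local operator is never identically zero at a point. Together with Lemma \ref{L:two} and \cite{JS}, this gives:
\begin{itemize}
\item $\Sigma_0$ corresponds to the pairs $i\ne j$ with $\Pi_i\simeq\Pi_j$, so $\dim\fs_0=p_\times(\Pi)$.
\item For $\beta$ of level $1$, the function $L(s,\beta)$ has at most a simple pole at $s=1$, and none unless $\beta\in\Sigma_1$. So $p_\wedge(\Pi)\le\dim\fs_1$.
\item Among the operators for positive $\beta$, only those with $\beta\in\Sigma_1$ are singular at $\lambda=\varpi$.
\end{itemize}
The connected group $S_0$ with Lie algebra $\fs_0$ has an open orbit on $\fs_1$ \cite{V}. Hence
\[ p_\wedge(\Pi)\le\dim\fs_1\le\dim\fs_0=p_\times(\Pi). \]
From now on we assume that equality holds. Then, for $\beta$ of level $1$, the function $L(s,\beta)$ has a simple pole at $s=1$ if $\beta\in\Sigma_1$, and is finite and nonzero there otherwise.

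\begin{lemma}\label{L:negative}
Let $y\in\mathfrak a$ be real and nonzero. Suppose that some $X$ in the open orbit of $\fs_1$ has all its $y$-weights $\le0$. Then $(\varpi,y)<0$.
\end{lemma}

\begin{proof}
The map $\ad X:\fs_0\to\fs_1$ is bijective. So $\fs$ is semisimple, and $2\varpi$ is the neutral element of a triple through $X$. We may assume that $\fs$ is simple and use its Killing form. The bijection $(\ad X)^{2j}:\fs_{-j}\to\fs_j$ does not increase $y$-weights, so $\tr(y|\fs_j)\le0$ for $j>0$. Hence $(\varpi,y)=2\sum_{j>0}j\,\tr(y|\fs_j)\le0$.

If equality holds, then $\tr(y|\fs_1)=0=\tr(y|\fs_0)$. The determinant of $\ad X:\fs_0\to\fs_1$ is then unchanged when $X$ is replaced by its component of $y$-weight $0$. That component commutes with $y$, so the determinant vanishes, a contradiction.
\end{proof}

\subsection{\bf Square-integrability}
Let $E(\phi,\lambda)$ be the Eisenstein series on $G$ induced from $\sigma_\lambda$, with intertwining operators $M(w,\lambda)$. Let $W_0$ be the Weyl group of $\Sigma_0$, and put
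\[ D_0(\lambda)=\prod_{\beta\in\Sigma_0,\ \beta>0}\beta(\lambda),\qquad D_1(\lambda)=\prod_{\beta\in\Sigma_1}\beta(\lambda-\varpi). \]
The function $D_1E$ is holomorphic near $\varpi$, since its cuspidal constant terms are \cite[IV.1.9]{MW}. For $\beta\in\Sigma_0$ one has $M(s_\beta,\lambda)=-1$ on the hyperplane $\beta(\lambda)=0$, by \cite[Prop. 6.3]{KS}. The functional equation shows that $E$ vanishes on this hyperplane. We may therefore define
\[ \mathcal E(\phi)=\frac{D_1(\lambda)}{D_0(\lambda)}\,E(\phi,\lambda)\Big|_{\lambda=\varpi}. \]
This is an equivariant map from $\Ind\,\sigma_\varpi$ to automorphic forms. When $\Pi$ is cuspidal, it is just the residue of $E$.

\begin{lemma}\label{L:L2}
The forms $\mathcal E(\phi)$ are square-integrable.
\end{lemma}

\begin{proof}
Put $\phi_\lambda=|W_0|^{-1}\sum_{u\in W_0}\sgn(u)M(u^{-1},u\lambda)\phi$. This family is holomorphic near $\varpi$, and it satisfies $\phi_\varpi=\phi$ and $M(u,\lambda)\phi_\lambda=\sgn(u)\phi_{u\lambda}$. We may use it in place of $\phi$ to compute $\mathcal E(\phi)$.

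Let $F_w(\lambda)$ be the term indexed by $w$ in a cuspidal constant term of $D_1(\lambda)E(\phi_\lambda,\lambda)$. Then $F_{wu}(\lambda)=\sgn(u)F_w(u\lambda)$. So the coset $wW_0$ contributes
\begin{equation}\label{E:divided}
D_0(\lambda)^{-1}\sum_{u\in W_0}\sgn(u)F_w(u\lambda)\Big|_{\lambda=\varpi}
\end{equation}
to the constant term of $\mathcal E(\phi)$, and this has exponent with real part $w\varpi$.

Factoring $M(w,\lambda)$ into operators of rank one shows that the holomorphic function $F_w$ is divisible by $e_w(\lambda-\varpi)$, where $e_w$ is the product of the $\beta\in\Sigma_1$ with $w\beta>0$. Let $\mathfrak u_w\subset\fs_1$ be the sum of the other root spaces. It is stable under the Borel subgroup $B_w\subset S_0$ whose roots are those with $w\beta<0$. By Borel's theorem, the cohomology ring of $S_0/B_w$ is the quotient of $\C[\mathfrak a]$ by the ideal generated by the $W_0$-invariants of positive degree. Up to sign, $e_w$ represents the Euler class of the homogeneous bundle with fiber $\fs_1/\mathfrak u_w$.

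Suppose that $\mathfrak u_w$ misses the open orbit. Then an element of that orbit gives a nowhere vanishing section of the bundle, so $e_w$ lies in the ideal. The operation in (\ref{E:divided}) preserves holomorphy and is linear over $W_0$-invariants. Hence (\ref{E:divided}) vanishes.

So only those $w$ for which $\mathfrak u_w$ meets the open orbit contribute. For such $w$, Lemma \ref{L:negative} gives $(w\varpi,wy)<0$ whenever $wy$ is dominant and nonzero. This is Langlands' criterion for square-integrability \cite[I.4.11]{MW}.
\end{proof}

\subsection{\bf Nonvanishing}

\begin{lemma}\label{L:whit}
The $(U,\psi_M)$-coefficient of $\mathcal E(\phi)$ is nonzero for some $\phi$ which is spherical outside $S$.
\end{lemma}

\begin{proof}
This coefficient is the Whittaker coefficient on $M$ of the constant term along $P$. The constant term of $E(\phi,\lambda)$ is a sum of Eisenstein series $E^M(M(w,\lambda)\phi,w\lambda)$. Exactly one index $w=w_1$ satisfies $w\varpi=-\varpi$, and for the others $(w\varpi,\varpi)>-(\varpi,\varpi)$. So near $\lambda=\varpi$ the center of $M$ separates the term $w_1$ from the others, and it is enough to treat this term.

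Take $\phi$ factorizable. By the Gindikin--Karpelevich and Casselman--Shalika formulas, the Whittaker coefficient of this term at a suitable point, multiplied by $D_1/D_0$, is a nowhere vanishing multiple of
\[ \left(\frac{D_1(\lambda)}{D_0(\lambda)}\prod_{\beta(\varpi)>0}L(\beta(\lambda),\beta)\prod_{\beta>0}L(1+\beta(\lambda),\beta)^{-1}\right)\cdot\prod_{v\in S}\mathcal W_v(M_v(w_1,\lambda)\phi_v), \]
where $\mathcal W_v$ is the Jacquet integral on $M(k_v)$. The first factor is holomorphic and nonzero at $\varpi$. Indeed, $D_1$ cancels the poles of level $1$ and $D_0$ cancels the zeros of level $0$. The remaining L-values are finite and nonzero by Lemma \ref{L:two}, by our assumption, and by the nonvanishing of Rankin--Selberg L-functions at $s=1$ \cite{Sh}.

For $v\in S$, take a holomorphic section which is compactly supported, modulo $P$, in the open cell $Pw_1U_P$. The local factor is then a Jacquet integral on $M(k_v)$ applied to an arbitrary vector. It is entire and can be made nonzero at $\varpi$. By density, there is a flat section, finite under the maximal compact subgroup, for which the local factor has no zero at $\varpi$ along a fixed generic line. The whole product is holomorphic, so it is nonzero at $\varpi$.
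\end{proof}

We can now finish the proof of Proposition \ref{P:residual}. By Lemma \ref{L:L2}, the image of $\mathcal E$ is a direct sum of irreducible representations in the discrete spectrum. By Lemma \ref{L:whit}, some summand $\Theta$ is spherical outside $S$ and supports $(U,\psi_M)$. It is a quotient of $\Ind\,\sigma_\varpi$, so its Satake parameters are $c_vq_v^{-\varpi}$. These are conjugate to $c_v^{-1}q_v^{\varpi}$, since the Weyl group of $E_8$ contains $-1$. \qed

\section{\bf Image of the Adjoint Lifting}\label{S:proofs}

Let $m(\Pi)$ be the multiplicity of the trivial character in a unitary isobaric $\Pi$. It is the order of the pole of $L^S(s,\Pi)$ at $s=1$. If $c(\Pi_v)$ meets $\Gamma$ for all $v\notin S$, then (\ref{E:identity}) gives
\begin{equation}\label{E:orders}
p_\times(\Pi)=p_\wedge(\Pi)+m(\Pi).
\end{equation}

\subsection{\bf Proof of Theorem \ref{T:general}}
The inequality is part of Proposition \ref{P:residual}. Assume equality, and let $\Theta$ be the space of smooth vectors of the representation constructed there. Each $\Theta_v$ is unitary. By Proposition \ref{P:unitary}, for $v\notin S$ we may write
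\[ c_v=\zeta_v\gamma_v,\qquad\zeta_v\in\mu_3,\quad\gamma_v\in\Gamma. \]
Then $\det(c_v)^2=\zeta_v$ and $\det(c_v)^3=\det\gamma_v$. Hence $\omega^6=1$, and $\Pi_0=\Pi\otimes\omega^{-2}$ has Satake parameters $\gamma_v$. A cubic twist changes neither $p_\wedge$ nor $p_\times$, so $m(\Pi_0)=0$ by (\ref{E:orders}). Since $\gamma_v$ is conjugate to its inverse in $\GL_8(\C)$, we also have $\Theta_v\simeq\Theta(\gamma_v)$.
\vskip 5pt

Proposition \ref{P:nonzero} now provides a group $H=H_K$ and a function $\mathcal D=\mathcal D(\varphi)$ on $H(k)\backslash H(\A)$ with a nonzero Whittaker coefficient. It is smooth and of uniform moderate growth. Enlarge $S$ so that $H$ is unramified and $\mathcal D$ is spherical outside $S$.

For $v\notin S$, let $I_v$ be the annihilator of $\mathcal D$ in the spherical Hecke algebra of $H(k_v)$. Every maximal ideal containing $I_v$ comes from an irreducible spherical subquotient of $J(\Theta_v)$. By Proposition \ref{P:local},
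\begin{equation}\label{E:hecke}
\text{every Satake parameter $t$ at which $I_v$ vanishes has $\Ad(t)$ conjugate to $\gamma_v$.}
\end{equation}
Taking determinants shows that $K$ corresponds to $\omega^3$. Moreover, there are only finitely many such $t$, so $I_v$ has finite codimension.
\vskip 5pt

We claim that $\mathcal D$ is cuspidal. If not, let $R$ be a proper standard parabolic subgroup of $H$, minimal among those along which $\mathcal D$ has nonzero constant term. A translate of the normalized constant term restricts to a nonzero cuspidal function $\mathcal D'$ on the Levi subgroup $L_R$, spherical outside $S$. The spherical Hecke algebra of $L_R(k_v)$ is finite over that of $H(k_v)$. Hence $\mathcal D'$ is finite under $Z_R(k_v)$ for each $v\notin S$, where $Z_R$ is the split center of $L_R$.

By weak approximation, finitely many of these groups, together with $Z_R(k)$ and a compact open subgroup of the finite adelic points fixing $\mathcal D'$, generate a dense subgroup of $Z_R(\A)$. So $\mathcal D'$ is $Z_R(\A)$-finite. An eigenvector in the span of its central translates is rapidly decreasing modulo the center. It therefore has a nonzero projection to an irreducible cuspidal representation $\tau$ of $L_R$, and the ideals $I_v$ vanish at the Satake parameters of $\tau$.

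Now restrict $\Ad$ to the L-group of $L_R$. It contains the trivial representation, and each of its summands has an automorphic transfer: a Hecke character, a twist of $\tau$ or of its dual, the Gelbart--Jacquet lift of $\tau$ \cite{GJ}, or a quadratic automorphic induction. By (\ref{E:hecke}) and the uniqueness of isobaric decompositions \cite{JS}, we get $m(\Pi_0)>0$. This contradiction proves the claim.
\vskip 5pt

Thus $\mathcal D$ is rapidly decreasing, and it is the uniformly convergent sum of its projections to irreducible cuspidal representations. One of these projections has a nonzero Whittaker coefficient. By (\ref{E:hecke}), the corresponding cuspidal representation of $H_K$ has weak adjoint lift $\Pi_0$. \qed

\subsection{\bf Proof of Theorem \ref{T:image}}
\begin{itemize}
\item (i) $\Longrightarrow$ (iii): the function $L^S(s,\pi\times\pi^\vee)=\zeta^S(s)L^S(s,\Pi)$ has a simple pole at $s=1$ for large $S$, so $m(\Pi)=0$.
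\item (iii) $\Longrightarrow$ (ii): the central character is trivial, and (\ref{E:orders}) gives $p_\wedge=p_\times$ when $S$ is large. Shrinking $S$ does not change $p_\times$ and cannot decrease $p_\wedge$. So the equality holds for every $S$, by the inequality in Theorem \ref{T:general}.
\item (ii) $\Longrightarrow$ (i): by Theorem \ref{T:general}, $\Pi$ is the weak adjoint lift of a cuspidal representation of $\SL_3$. This occurs in the restriction of a cuspidal representation $\pi$ of $\GL_3$ \cite[Chap. 4]{HS}, and then $\Pi=\Ad(\pi)$. \qed
\end{itemize}

\subsection{\bf Proof of Corollary \ref{C:poles}}
Here $p_\times(\Pi)=1$. By Theorem \ref{T:general}, a pole is simple and forces $\Pi$ to have the stated form, with $\chi=\omega^2$. Conversely, if $\Pi=\Pi_0\otimes\chi$ is as stated, then $\Pi_0$ is cuspidal and $m(\Pi_0)=0$. So (\ref{E:orders}) gives a pole for large $S$, and hence for every $S$. \qed

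\end{document}
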